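\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
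\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bG}{\mathbf G}
\newcommand{\oX}{\overline X}
\newcommand{\oZ}{\overline Z}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\Zl}{Z_{\log}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Differential operators on spherical varieties]{Differential
operators on spherical varieties and gluing of $D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebra $\cD(X)$ of global differential operators on
any smooth spherical variety $X$ is finitely generated, noetherian and
Auslander--Gorenstein. Its associated graded algebra is the whole ring of
functions on $T^*X$, whose spectrum has symplectic singularities.

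For a class of homogeneous spaces which contains $G/U_P$ and $G/[P,P]$
for every parabolic subgroup $P$, we show that $\cD(X)$ is simple, of
injective dimension $\dim X$. Both properties fail for a cone over the
flag variety of $SL(4)$. We also extend the gluing theorem of
Bezrukavnikov, Braverman and Positselskii from $G/U$ to all the spaces
$G/[P,P]$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
For a normal variety $Y$ over $\CC$ we write $\cD(Y)$ for the algebra of
global differential operators on its smooth locus. If $Y$ is affine, this
is Grothendieck's ring of differential operators on $\cO(Y)$. Two
classical facts hold when $Y$ is affine and smooth:

a) $\cD(Y)$ is finitely generated and noetherian, and
$\gr\cD(Y)=\cO(T^*Y)$;

b) $\cD(Y)$ is simple, and its injective dimension is $\dim Y$.

Neither survives in general: for the cone over a smooth plane cubic,
$\cD(Y)$ is neither noetherian nor simple \cite{BGG}.

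Let $G$ be a simply connected semisimple group and $U$ a maximal
unipotent subgroup. Bezrukavnikov, Braverman and Positselskii \cite{BBP}
described the category of $\cD(G/U)$-modules by gluing, and deduced that
$\cD(G/U)$ is noetherian of injective dimension $\dim G/U$. The remaining
parts of a) and b) for $G/U$ are due to Levasseur and Stafford \cite{LS}
and to Ginzburg and Riche \cite{GR}. Recently Hsu \cite{Hs} obtained
noetherianity, simplicity, the description of $\gr\cD$, Bernstein's
inequality and a gluing theorem for $G/[P,P]$, when $P$ is a maximal
parabolic subgroup and $G$ is almost simple and not of type $E$ or $F$.
Affine toric varieties had been treated earlier by Musson \cite{Mu}.

\subsection{Spherical varieties}
All these examples are spherical: they are normal, and a Borel subgroup
of a connected reductive group acts on them with an open orbit. We show
that a) needs no other hypothesis.

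\begin{Thm}\label{T:one}
Let $X$ be a smooth spherical variety of dimension $n$.
\begin{enumerate}
\item The algebra $\cO(T^*X)$ is finitely generated, and its spectrum has
symplectic singularities.
\item $\gr\cD(X)=\cO(T^*X)$. Hence $\cD(X)$ is finitely generated and
(left and right) noetherian.
\item $\cD(X)$ is Auslander--Gorenstein and Cohen--Macaulay. Its
injective dimension is $2n-d\ge n$, where $d$ is the least
Gelfand--Kirillov dimension of a non-zero finitely generated left or
right module.
\end{enumerate}
\end{Thm}

The theorem applies to a singular spherical variety through its smooth
locus. It does not extend to complexity one, since the cubic cone is a
normal $\Gm$-surface. Part (1) was known for $G/U$ \cite{GR,Ga}, and more
generally for quasi-affine horospherical homogeneous spaces by Fu and Liu
\cite{FL}. For $G/U_P$, where $U_P$ is the unipotent radical of a
parabolic subgroup $P$, finite generation was proved by Gannon and
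Webster \cite{GW} when $G$ is $GL(n)$ or $SL(n)$. Since $G/U_P$ is
spherical under $G\times P/U_P$, Theorem \ref{T:one} covers it in all
types.

Property b) does need a further hypothesis.

\begin{Thm}\label{T:two}
Let $P$ be a parabolic subgroup of a simply connected semisimple group
$G$, and $H\supset U_P$ a connected normal subgroup of $P$. Suppose that
$X=G/H$ has a $G$-invariant volume form; this is so for $H=U_P$ and for
$H=[P,P]$. Then $\cD(X)$ is simple, every non-zero finitely generated
module over it has Gelfand--Kirillov dimension at least $\dim X$, and its
injective dimension equals $\dim X$.
\end{Thm}

\begin{Thm}\label{T:three}
Let $Y$ be the closure of the orbit of a highest weight vector in the
irreducible $SL(4)$-module with highest weight
$\varpi_1+\varpi_2+4\varpi_3$. Then $\cD(Y)$ is not simple, and its
injective dimension is greater than $\dim Y$.
\end{Thm}

This $Y$ is a normal affine spherical variety, and $\cO(Y)$ is a simple
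$\cD(Y)$-module by \cite{LS}. Its canonical class has infinite order. We
expect b) to hold for every affine spherical variety with trivial
canonical class, but we have not proved this beyond Theorem \ref{T:two}.

\subsection{Gluing}\label{SS:glue}
Let $\cM(\cD)$ denote the category of left modules over a ring $\cD$, and
$\cM(D_X)$ that of quasi-coherent $D$-modules on $X$. Consider finitely
many exact functors $L_Q$ from an abelian category to abelian categories
$\cB_Q$, with right adjoints $\Gamma_Q$ such that
$L_Q\Gamma_Q=\mathrm{Id}$. The category \emph{glued} from the $\cB_Q$ is
the category of coalgebras over the comonad $(L_Q\Gamma_{Q'})_{Q,Q'}$ on
$\prod\cB_Q$. This notion goes back to Kazhdan and Laumon \cite{KL}. By
\cite[\S2]{BBP}, the original category is equivalent to the glued one if
no non-zero object is killed by all the $L_Q$.

Let $G$ be simply connected and semisimple, and let $\cP(L)$ be the finite
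set of parabolic subgroups with a given Levi factor $L$. For $Q\in\cP(L)$
put $X_Q=G/[Q,Q]$.

\begin{Thm}\label{T:four}
Let $P\in\cP(L)$ and $\cD=\cD(X_P)$. There are isomorphisms
$\cD(X_Q)\simeq\cD$, $Q\in\cP(L)$, such that no non-zero $\cD$-module is
killed by all the localization functors
$L_Q:\cM(\cD)\to\cM(D_{X_Q})$. Thus $\cM(\cD)$ is glued from the
categories $\cM(D_{X_Q})$, $Q\in\cP(L)$.
\end{Thm}

When $L$ is a torus, this is the main result of \cite{BBP}. The analogous
statement for $G/U_P$ is false (Remark \ref{R:UP}), so we prove Theorems
\ref{T:one} and \ref{T:two} without gluing.

Theorem \ref{T:one} is proved in Section \ref{S:sph}. We apply the
minimal model program to a logarithmic cotangent bundle, using Knop's
results on the moment map \cite{Kn}; birational geometry was brought to
this problem in \cite{FL}. We then quantize the smooth locus of a
terminal model, as Losev does in \cite{Lo2}.

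The other theorems are proved in Section \ref{S:hom}. Theorems
\ref{T:two} and \ref{T:four} follow from one non-vanishing statement,
which replaces the Shapovalov-type computation of \cite{BBP}. It is a
form of the translation principle, and the inequality for the Casimir
operator behind it is the one Vogan uses in the weakly fair range
\cite{Vo}. We pass to Bernstein's inequality by Joseph's counting
argument, in the form given by Bavula \cite{Ba} and used also in
\cite{Hs}.

\section{Differential operators on a spherical variety}\label{S:sph}

\subsection{Notation}
In this section $G$ is connected and reductive, and $X$ is a smooth
spherical $G$-variety with open orbit $X_0$. Put $Z=T^*X$ and $R=\cO(Z)$,
and let $\omega$ be the symplectic form on $Z$. Removing the orbits of
codimension at least two changes neither $R$ nor $\cD(X)$, so we assume
that there are none. We use two standard facts.

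(S1) $X$ is an open subset of a smooth projective toroidal embedding
$\oX$ of $X_0$. The boundary $\partial=\oX\setminus X_0$ has simple
normal crossings, and $\fg$ generates $T_{\oX}(-\log\partial)$. Each
closed orbit contains a point at which the kernel of
$\fg\to T_{\oX}(-\log\partial)$ is $\fs$, the Lie algebra of the
horospherical type of $X_0$. See \cite{BiB} and \cite[\S29]{Ti}.

(S2) The closure of the image of the moment map $T^*X_0\to\fg^*$ is
$G\fs^\perp$, and general $G$-orbits in $T^*X_0$ are coisotropic. See
\cite{Kn} and \cite[\S\S8, 25]{Ti}.

Let $\Zl$ be the total space of $\Omega^1_{\oX}(\log\partial)$ and let
$\Delta\subset\Zl$ be the preimage of $\partial$. A \emph{stratum} is an
irreducible component of the intersection of a non-empty set of
components of $\Delta$. By (S1), $\Zl$ is a subbundle of
$\oX\times\fg^*$, so the moment map $\Phi:\Zl\to\fg^*$ is projective. Let
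$\pi:\Zl\to S$ be its Stein factorization; $S$ is affine. There is also a
natural birational morphism $Z\to\Zl$.

In local coordinates one sees that the divisor of $\omega^n$ on $\Zl$ is
$-\Delta$. For a divisorial valuation $v$ of $\CC(Z)$ put
$a(v)=1+\operatorname{ord}_v(\omega^n)$. If $v$ has a center on $\Zl$,
this integer is its log discrepancy for the pair $(\Zl,\Delta)$. Hence
$a(v)\ge0$, and $a(v)=0$ only if the center is a stratum.

\begin{Lem}\label{L:toric}
Every stratum dominates $S$. A general fiber $F$ of $\pi$ is a smooth
projective toric variety with open orbit $F_0=F\setminus\Delta$.
\end{Lem}

\begin{proof}
A stratum contains the preimage of a closed orbit of $\oX$. By (S1) and
(S2) its image under $\Phi$ is $G\fs^\perp=\Phi(\Zl)$. This gives the
first claim, because $S$ is finite over $\Phi(\Zl)$.

By generic smoothness and adjunction, $\Delta|_F$ is a simple normal
crossing divisor and $K_F+\Delta|_F\sim0$. Let $\xi=\Phi(F)$ and
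$\alpha\in F_0$. The image of $d\Phi_\alpha$ is the annihilator of the
stabilizer $\fg_\alpha$, and it equals $T_\xi\Phi(\Zl)$. Hence
$\fg_\alpha$ does not depend on $\alpha$, and it acts trivially on $F$.
The tangent space $T_\alpha F=\ker d\Phi_\alpha$ is the skew-orthogonal
complement of $\fg\alpha$. For general $\alpha$ it lies in $\fg\alpha$ by
(S2), so it equals $\fg_\xi\alpha$. Therefore the image $J$ of
$G_\xi^\circ$ in $\operatorname{Aut}F$ is a connected linear group which
acts transitively on $F_0$ with finite stabilizers.

The wedge product of a basis of $\operatorname{Lie}J$ is a non-zero
section of $\cO(-K_F-\Delta|_F)\simeq\cO_F$, so it vanishes nowhere. Thus
$\Omega^1_F(\log\Delta|_F)$ is trivial. By Deligne's theorem its global
sections inject into $H^1(F_0,\CC)$, which injects into $H^1(J,\CC)$. A
connected linear group with $b_1(J)\ge\dim J$ is a torus.
\end{proof}

\begin{Lem}\label{L:phi}
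There is a non-zero $\varphi\in R$ such that $v(\varphi)<0$ for every
divisorial valuation $v$ with a center on $\Zl$ and with $a(v)=0$.
Moreover, the generic fiber of $Z\to S$ is the complement of an effective
ample divisor in the generic fiber of $\pi$.
\end{Lem}

\begin{proof}
By Lemma \ref{L:toric} the geometric generic fiber of $\pi$ is toric. It
therefore has an effective ample divisor whose support is the whole
boundary. Summing Galois conjugates and taking a multiple, we get a
divisor $A=\sum m_i\Delta_i$ on $\Zl$, with $m_i>0$ for every component
$\Delta_i$ of $\Delta$, which is very ample on the generic fiber.

Since $S$ is affine, the base locus of $|A|$ does not dominate $S$, so it
contains no stratum. A general section of $\cO(A)$ is then a function
$\varphi_0\in\cO(T^*X_0)$ whose divisor is $-A$ near the generic point of
each stratum. In particular $v(\varphi_0)<0$ for all $v$ in question.

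Let $O\subset X$ be an orbit of codimension one and $\Delta_i$ the
corresponding component. The residue is a non-zero regular function on
$\Delta_i$, and it vanishes on the image of $T^*X|_O$. As $\Delta_i$ is
proper over $S$, this function is integral over $\cO(S)$, so its zero set
does not dominate $S$. Hence some non-zero $g\in\cO(S)$ vanishes on all
the divisors $T^*X|_O$. This proves the last assertion. For large $N$ the
function $\varphi=g^N\varphi_0$ lies in $R$. It has the required
property, because $v(g)=0$ when the center of $v$ dominates $S$.
\end{proof}

\subsection{Proof of Theorem \ref{T:one}(1)}
Choose a smooth variety $\tZ$, projective over $\Zl$, which contains $Z$
as the complement of a simple normal crossing divisor $\sum E_j$, and on
which $\varphi$ defines a morphism to $\mathbb P^1$. Write
\[
\operatorname{div}(\omega^n)=\sum(a_j-1)E_j,\qquad
\operatorname{div}(\varphi)=\Gamma+\sum v_jE_j,
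\]
where $\Gamma\ge0$ contains no $E_j$. We have $a_j\ge0$, and $v_j<0$ if
$a_j=0$. For a small rational $\epsilon>0$ put
\[
\Theta=\epsilon\Gamma+\sum c_jE_j,\qquad
c_j=\begin{cases}1+\epsilon v_j/2&\text{if }a_j=0,\\
1/2&\text{if }a_j\ge1.\end{cases}
\]
The divisors $E_j$ with $a_j=0$ lie in $\varphi^{-1}(\infty)$, so they do
not meet $\Gamma$. Hence $(\tZ,\Theta)$ is Kawamata log terminal for
small $\epsilon$. Further,
\[
K_{\tZ}+\Theta\ \sim_\QQ\ E:=\sum(a_j-1+c_j-\epsilon v_j)E_j ,
\]
and all coefficients of $E$ are positive. By the last assertion of Lemma
\ref{L:phi}, $E$ is big over $S$.

The log canonical ring of a Kawamata log terminal pair with relatively
big adjoint $\QQ$-divisor is finitely generated over the base
\cite[Theorem 1.2]{BCHM}. So $\bigoplus_mH^0(\tZ,mNE)$ is finitely
generated for sufficiently divisible $N$. The algebra
$R=\bigcup_mH^0(\tZ,mNE)$ is a quotient of it, and is finitely generated
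too.

Put $\oZ=\Spec R$, a normal variety. The generic fiber of $Z\to S$ is
affine, so $Z\to\oZ$ is birational. The ring $R$ is the intersection of
the local rings of the prime divisors of $Z$, and a defining family of
valuations of a Krull domain includes all its essential valuations. Thus
every prime divisor of $\oZ$ comes from $Z$. Consequently $\omega$ is
symplectic on the smooth locus of $\oZ$, and $K_{\oZ}=0$.

Let $v$ be a divisorial valuation with a center on $\oZ$. It is
non-negative on $\cO(S)$, so it has a center on $\Zl$. Since
$v(\varphi)\ge0$, Lemma \ref{L:phi} gives $a(v)\ge1$. So the
singularities of $\oZ$ are canonical of index one, hence rational and
Gorenstein. A rational Gorenstein variety with a symplectic form on its
smooth locus has symplectic singularities \cite{Na1}. \qed

\begin{Lem}\label{L:term}
There is a smooth symplectic $\Gm$-variety $Z'$ which contains $Z$, with
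its form and its dilation action, as an open subset, and which satisfies
$\cO(Z')=R$ and $H^1(Z',\cO)=H^2(Z',\cO)=0$.
\end{Lem}

\begin{proof}
Take a smooth $\Gm$-variety, projective over $\oZ$, which contains $Z$ as
a dense open subset. On it, $\operatorname{div}(\omega^n)$ is a canonical
divisor which is effective, exceptional over $\oZ$, and disjoint from
$Z$. Run a minimal model program with scaling over $\oZ$; it terminates
by \cite{BCHM}. The curves contracted at each step lie in
$\operatorname{div}(\omega^n)$, so $Z$ is untouched. Each step is
equivariant, because $\Gm$ is connected.

We arrive at a variety $Z^+\supset Z$ with terminal singularities. By the
negativity lemma $\operatorname{div}(\omega^n)=0$ on $Z^+$, so $Z^+$ has
symplectic singularities. Being terminal, it is smooth outside
codimension four \cite{Na2}. It is also Cohen--Macaulay, and
$H^{>0}(Z^+,\cO)=0$ because $Z^+$ and $\oZ$ have rational singularities.
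The local cohomology sequence shows that the smooth locus $Z'$ of $Z^+$
has the required properties.
\end{proof}

\subsection{Twisted differential operators}\label{SS:tdo}
A TDO on a smooth variety $X$ is a filtered sheaf of algebras $D$ with a
graded Poisson isomorphism $\gr D\simeq\operatorname{Sym}T_X$. By
\cite[\S2]{BB}, isomorphism classes of TDO form a complex vector space
with origin $D_X$. Conjugation by a line bundle $\cL$ adds a class
$c(\cL)$, which is additive in $\cL$, and
$[D^{\mathrm{op}}]=c(K_X)-[D]$. Call a filtered algebra \emph{even} if it
has a filtered anti-automorphism acting on $\gr_j$ by $(-1)^j$. An even
TDO thus has class $\frac12c(K_X)$.

\subsection{Proof of Theorem \ref{T:one}(2)}
A \emph{graded quantization} of $Z'$ is a flat and complete
$\CC[[\hbar]]$-deformation $\cA$ of the Poisson sheaf $\cO_{Z'}$, with a
compatible pro-rational action of $\Gm$ for which $\hbar$ has degree one.
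Since $H^1(Z',\cO)=H^2(Z',\cO)=0$, there is a graded quantization $\cA$
isomorphic to its opposite, in which $\hbar$ is replaced by $-\hbar$. It
is the canonical quantization of \cite{BK}; see
\cite[\S\S2.2, 2.3]{Lo1}.

Any graded quantization of $Z'$ gives a TDO on $X$: restrict it to $Z$,
push it forward to $X$, take the direct sum of the homogeneous
components, and set $\hbar=1$. For $\cA$ this TDO is even, so its class
is $\frac12c(K_X)$.

We now remove the twist. Extend the pull-back of $K_X^{-1}$ to an
equivariant line bundle $\cL$ on $Z'$, by taking the closure of a
$\Gm$-stable divisor. Let $\mathfrak Z\to Z'$ be the $\mu_2$-gerbe of
square roots of $\cL$, with tautological line bundle $\cN$. It is \'etale
over $Z'$, so $\cA$ pulls back to it. The obstructions to deforming $\cN$
equivariantly to a locally free right $\cA$-module $\cN_\hbar$ lie in
weight spaces of $H^2(\mathfrak Z,\cO)=H^2(Z',\cO)=0$. So $\cN_\hbar$
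exists. The group $\mu_2$ acts trivially on
$\cA'=\mathcal End_\cA(\cN_\hbar)$, which is therefore a graded
quantization of $Z'$.

Over $X$, the degree zero part of $\cN_\hbar$ is the tautological square
root of $K_X^{-1}$, and it freely generates $\cN_\hbar$. Hence the TDO of
$\cA'$ is obtained from that of $\cA$ by conjugation with $K_X^{-1/2}$.
Its class is zero, that is, it is $D_X$.

Since $H^1(Z',\cO)=0$, a homogeneous $r\in R$ of degree $j$ lifts, one
power of $\hbar$ at a time, to a global section of $\cA'$ of degree $j$.
This section defines a differential operator of order $\le j$ on $X$ with
symbol $r$. Thus the inclusion $\gr\cD(X)\subset R$ is an equality. \qed

\subsection{Proof of Theorem \ref{T:one}(3)}
Put $\cD=\cD(X)$. For a finitely generated module $N$ let $j(N)$ be the
least $i$ with $\Ext^i(N,\cD)\ne0$. The ring $\gr\cD$ is a Gorenstein
domain of dimension $2n$. By \cite{Bj}, $\cD$ is therefore
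Auslander--Gorenstein: it has finite injective dimension, the same on
both sides, and $j(N')\ge i$ for all $N'\subset\Ext^i(N,\cD)$. Moreover,
$j(N)=2n-\dim\operatorname{Supp}\gr N$ for any good filtration on $N$. As
$\gr\cD$ is commutative and finitely generated,
$\GK N=\dim\operatorname{Supp}\gr N$ by \cite{MS}. Hence
$j(N)+\GK N=2n$, which is the Cohen--Macaulay property.

A module of dimension $d$ has non-zero $\Ext^{2n-d}$. Conversely, if
$\Ext^i(N,\cD)\ne0$, then this module has dimension at most $2n-i$, so
$i\le2n-d$. Finally $d\le n$, because the cyclic module $\cO(X)$ has
$\gr\cO(X)=R/R_{>0}$. \qed

\section{Differential operators on $G/H$}\label{S:hom}

\subsection{Notation}\label{SS:not}
Let $G$, $P$, $H$ and $X$ be as in Theorem \ref{T:two}, and put
$\cD=\cD(X)$. Fix a Levi factor $L\subset P$, a maximal torus
$T\subset L$, and positive roots compatible with $P$. Then
$H=K\ltimes U_P$ with $K$ connected and normal in $L$. Put $M=L/K$ and
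$\fu=\operatorname{Lie}U_P$. We identify $\fg^*$ with $\fg$, and $\fm$
with the orthogonal complement of $\fk$ in $\fl$. The group
$\bG=G\times M$ acts on $X$, and $X$ is $\bG$-spherical by the Bruhat
decomposition. So Theorem \ref{T:one} applies.

Let $\Lambda$ be the lattice of characters of $T$ trivial on $T\cap K$,
and put $\ft_M^*=\Lambda\otimes\CC$. We write $(\,,)$ for the invariant
complex bilinear form, and $|x|^2=(x,x)$. Decompose
$\rho=\rho_K+\rho_M+\rho_P$ according to the roots of $\fk$, $\fm$ and
$\fu$. The roots of $K$ are orthogonal to $\ft_M^*$. The existence of an
invariant volume form means that $2\rho_P\in\Lambda$.

We identify the center $\cZ$ of $U(\fm)$ with $\CC[\ft_M^*]^{W_M}$, so
that $z$ acts by $z(x)$ on a module with highest weight
$x-\rho_M-\rho_P$. We call $x$ the \emph{parameter} of such a module.

Put $\cU=U(\fg)/U(\fg)\fh$, a $(U(\fg),U(\fm))$-bimodule on which $P$
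acts by conjugation. The standard formula $\cD=(\cO(G)\otimes\cU)^H$
gives
\[
\cD=\bigoplus_VV^*\otimes\Hom_\fg(\cU,V\otimes\cU),
\]
where $V$ runs over the irreducible $G$-modules. For any
finite-dimensional $V$, let $[v^*,\alpha]$ be the operator given by
$v^*\in V^*$ and $\alpha:\cU\to V\otimes\cU$. Then
$[v^*,\alpha][w^*,\beta]=[v^*\otimes w^*,(1\otimes\beta)\alpha]$. Right
multiplication on $\cU$ gives an embedding $U(\fm)\subset\cD^G$.

Take $\alpha:\cU\to V^*\otimes\cU$ and $\beta:\cU\to V\otimes\cU$, and let
$\beta^\flat:V^*\otimes\cU\to\cU$ be adjoint to $\beta$. For dual bases
$v_i$, $v_i^*$ and $z\in\cZ$ we obtain
\begin{equation}\label{E:prod}
\sum_i[v_i,\alpha]\,z\,[v_i^*,\beta]
=\beta^\flat\circ(1\otimes z)\circ\alpha\in\cD^G .
\end{equation}

\begin{Lem}\label{L:inv}
We have $R^G=\CC[\fm]$, $\cD^G=U(\fm)$ and $\cD^\bG=\cZ$. Every non-zero
$\bG$-stable ideal of $R$ contains a non-zero invariant.
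\end{Lem}

\begin{proof}
We have $Z=G\times^H(\fm+\fu)$. For $y\in\fm$ let $\delta(y)$ be the
product of $\det(\operatorname{ad}y|_\fu)$ and the discriminant of $\fm$.
No root of $\fu$ is orthogonal to $\rho_P\in\ft_M^*$, so $\delta\neq0$.
If $\delta(y)\ne0$, then $U_P$ acts simply transitively on $y+\fu$. Hence
the open subset $\delta\ne0$ of $Z$ is the affine variety
\begin{equation}\label{E:gen}
Z_\delta=G/K\times\fm_\delta .
\end{equation}
This gives the formula for $R^G$, and with it the other two.

The fibers of $Z_\delta\to\fm_\delta/\!/M$ are single $\bG$-orbits. So a
non-zero invariant function vanishes on any given proper closed
$\bG$-stable subset of $Z_\delta$. The last claim follows by the
Nullstellensatz, after clearing a power of $\delta$.
\end{proof}

\subsection{A non-vanishing statement}
The roots of $G$ which are not roots of $K$ cut $\Lambda\otimes\RR$ into
finitely many open chambers. We say that $\mu\in\Lambda$ is
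\emph{adapted} to $\chi\in\ft_M^*$ if $\mu$ lies in a chamber whose
closure contains $\re\chi$. Let $V_\mu$ and $E_\mu$ be the irreducible
representations of $G$ and $M$ with extremal weight $\mu$. Let
$\cD(\mu)$ be the $\bG$-isotypic component of $\cD$ of type
$V_\mu^*\boxtimes E_\mu$. The following result is proved in
\S\ref{SS:proof}.

\begin{Prop}\label{P:main}
Let $\mu$ be adapted to $\chi$, and let $z\in\cZ$ satisfy
$z(\chi+\mu)\ne0$. Then the left ideal $\cD\,z\,\cD(\mu)$ contains an
element of $\cZ$ which does not vanish at $\chi$.
\end{Prop}

\subsection{Proof of Theorem \ref{T:two}}
By Theorem \ref{T:one}, $R$ is finitely generated. Hence so is its
algebra of invariants under a maximal unipotent subgroup of $\bG$. Choose
generators of the latter which are homogeneous weight vectors, and lift
them to highest weight vectors in $\cD$. Let $\cB_1$ be a
finite-dimensional $\bG$-stable subspace which generates $\cD$ and
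contains these lifts, $1$, $\fg$ and $\fm$. Put $\cB_k=\cB_1^k$. Elements
of $\cB_k$ have order $O(k)$, and its weights have size $O(k)$. All
implied constants depend only on $X$ and $\cB_1$. We claim that for some
integer $c$,
\begin{equation}\label{E:lin}
\cD\,a\,\cB_{ck}=\cD\qquad\text{for all $k\geq1$ and }0\ne a\in\cB_k .
\end{equation}

\emph{Step 1.} For a dominant weight $\gamma$ of $\bG$ let $h(\gamma)$ be
the sum of its values on the positive coroots. A generator whose weight
has $h=0$ lies in $R^G=\CC[\fm]$. The center of $M$ acts trivially there,
so the generator is $\bG$-invariant. Hence a monomial of weight $\gamma$
in the generators has at most $h(\gamma)$ non-invariant factors. By
induction on the order, the isotypic component of $\cD$ with highest
weight $\gamma$ is generated, as a left $\cZ$-module, by its intersection
with $\cB_{h(\gamma)}$.

\emph{Step 2.} The Lie algebra of $\bG$ acts on $\cD$ by commutators with
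elements of $\cB_1$. Each element of a basis made of root vectors and
cocharacters satisfies a polynomial of degree $O(k)$ on $\cB_k$. By the
Poincar\'e--Birkhoff--Witt theorem, the $\bG$-module generated by $a$
therefore lies in $\cD a\cB_{O(k)}$. Let $N\subset\cB_k$ be an
irreducible submodule of it.

By Lemma \ref{L:inv} applied to $\gr(\cD N)$, we have
$(\cD N)^\bG\ne0$. These invariants are obtained by pairing $N$ with the
isotypic component of type $N^*$, and the pairing is left $\cZ$-linear.
So by Step 1, $\cB_{O(k)}N$ contains a non-zero $z\in\cZ$. Thus
$z\in\cD a\cB_{O(k)}$, and $z$ is a polynomial of degree $e=O(k)$.

\emph{Step 3.} In each chamber fix a basis $\mu_1,\dots,\mu_r$ of
$\Lambda\otimes\RR$ consisting of elements of $\Lambda$. Given $\chi$,
take a chamber whose closure contains $\re\chi$. There is a weight
$\mu=\sum k_i\mu_i$ with $1\le k_i\le e+1$ and $z(\chi+\mu)\ne0$. It is
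adapted to $\chi$. By Step 1 and the commutativity of $\cZ$,
\[
\cD z\cD(\mu)\subset\cD z\cB_{O(k)}\subset\cD a\cB_{O(k)},
\]
with constants independent of $\chi$. By Proposition \ref{P:main}, the
ideal $\cZ\cap\cD a\cB_{ck}$ of $\cZ$ has no zeros for a suitable $c$.
This proves \eqref{E:lin}.

Simplicity follows at once. Now let $m$ be a non-zero element of a
finitely generated left module $N$. By \eqref{E:lin}, the action map
\[
\cB_k\to\Hom_\CC(\cB_{ck}m,\cB_{(c+1)k}m)
\]
is injective. Hence $2\dim X=\GK\cD\le2\GK N$. The volume form gives
$\cD^{\mathrm{op}}\simeq\cD$, so the same holds for right modules. It
remains to apply Theorem \ref{T:one}(3). \qed

\subsection{Change of parabolic}
We turn to Theorem \ref{T:four}, so now $K=[L,L]$. Then $M$ is a torus,
$\fm$ is the center of $\fl$, and the chambers are the cones of regular
$Q$-dominant characters of $L$, for $Q\in\cP(L)$. Each $X_Q$ is
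quasi-affine and has an invariant volume form. Put $Z_Q=T^*X_Q$ and
$R_Q=\cO(Z_Q)$. A superscript $\mu$ denotes the $M$-weight space. For
$SL(n)$, isomorphisms of the kind considered in the next lemma are
studied in \cite{GS}.

\begin{Lem}\label{L:flop}
There is a $\bG$-equivariant Poisson isomorphism $R_P\simeq R_Q$, linear
over $\CC[\fm]$. There is a cocharacter $\eta$ of $M$ such that the two
gradings satisfy $\deg_Q=\deg_P+\langle\mu,\eta\rangle$ on $R_P^\mu$.
\end{Lem}

\begin{proof}
The variety $Y_Q=Z_Q/M=G\times^Q(\fm+\fu_Q)$ is projective over
$\fg\times\fm$. Its part over $\fm_\delta$ is $G/L\times\fm_\delta$; it
embeds in $\fg\times\fm$, with image independent of $Q$. Let $\overline Y$
be the normalization of the closure of this image. An exceptional divisor
of $Y_Q\to\overline Y$ would be the preimage of a hyperplane in $\fm$,
and so would contain the fiber $T^*(G/Q)$ over $0$. But this fiber is
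generically finite over its image in $\fg$, by Richardson's theorem.
Hence there is no exceptional divisor.

So $Y_P$ and $Y_Q$ share a $G\times\Gm$-stable open subset
$Y^\circ\supset G/L\times\fm_\delta$, whose complement has codimension at
least two in each. For $y\in\fm_\delta$, restriction gives an isomorphism
\[
\Pic Y^\circ=\Pic(G/Q)\longrightarrow\Pic(G/L\times\{y\})=\Lambda .
\]
By \eqref{E:gen}, the $M$-torsors $Z_P$ and $Z_Q$ both restrict to $G/K$
on this fiber. They are therefore isomorphic over $Y^\circ$, and
$R_P\simeq R_Q$. Invertible functions on $Y^\circ$ are constant, so the
automorphism group of the torsor is $M$. It follows that the isomorphism
commutes with $G$, and that the two dilation actions differ by a
cocharacter of $M$.

The two symplectic forms are $\bG$-invariant and have the same moment
map. Since the $\bG$-orbits in $Z_\delta$ are the fibers over
$\fm_\delta$, the difference of the forms is the pull-back of a $2$-form
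on $\fm_\delta$. This form extends to $\fm$, because its pull-back is
regular on $Z_P$ and $Z_P\to\fm$ is smooth and surjective. It has degree
one for dilations, whereas non-zero homogeneous polynomial $2$-forms have
degree at least two. So it vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{T:four}}
Let $\cD_j$ be the order filtration, and put
$F^Q_j=\bigoplus_\mu\cD^\mu_{j-\langle\mu,\eta\rangle}$. By Theorem
\ref{T:one}(2) and Lemma \ref{L:flop}, this is a $\bG$-stable
non-negative filtration of $\cD$, with associated graded Poisson algebra
$R_Q$. In particular $F^Q_0=\cO(X_Q)$. Transposition with respect to the
volume form of $X_P$, followed by the action of $\eta(-1)\in M$, shows
that $(\cD,F^Q)$ is even.

Elements $f\in F^Q_0$ act locally ad-nilpotently, so we can form the Ore
localizations $\cD[f^{-1}]$. When $(X_Q)_f$ is affine,
$\gr\cD[f^{-1}]=\cO(T^*(X_Q)_f)$. These localizations glue to an even TDO
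on $X_Q$. It is isomorphic to $D_{X_Q}$ by \S\ref{SS:tdo}, since
$K_{X_Q}$ is trivial. The resulting map $\cD\to\cD(X_Q)$ is the identity
of $R_Q$ on symbols, so it is an isomorphism. As $X_Q$ is quasi-affine,
the functor $L_Q(N)=\cO_{X_Q}\otimes_{\cO(X_Q)}N$ is exact, and its right
adjoint $\Gamma_Q$ satisfies $L_Q\Gamma_Q=\mathrm{Id}$.

Let $\mu$ lie in the chamber of $Q$. Then $\cO(X_Q)^\mu$ is irreducible
of type $V_\mu^*\boxtimes E_\mu$, and we claim that
\begin{equation}\label{E:free}
\cD(\mu)=\cZ\cdot\cO(X_Q)^\mu .
\end{equation}
The weight $\mu$ has multiplicity one in $V_\mu$. So by \eqref{E:gen},
every copy of $V_\mu^*\boxtimes E_\mu$ in $R_Q$ has the form
$\psi\cdot\cO(X_Q)^\mu$ with $\psi\in\CC[\fm_\delta]$. The functions in
$\cO(X_Q)^\mu$ have no common zero on $X_Q$, so $\psi\in\CC[\fm]$. Now
\eqref{E:free} follows by induction on the filtration.

Suppose that $L_Q(N)=0$ for all $Q$, and let $m\in N$. If $\mu$ is in the
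chamber of $Q$ and $f\in\cO(X_Q)^\mu$, then $(X_Q)_f$ is affine, so a
power of $f$ kills $m$. Hence $\cO(X_Q)^{k\mu}=(\cO(X_Q)^\mu)^k$ kills $m$
for large $k$. By \eqref{E:free}, every chamber thus contains a weight
$\mu$ with $\cD(\mu)m=0$. By Proposition \ref{P:main} with $z=1$, the
annihilator of $m$ in $\cZ$ has no zeros. Therefore $m=0$. \qed

\begin{Rem}\label{R:UP}
Let $P$ be a maximal parabolic subgroup of $SL(3)$. Then $G/U_P$ is the
variety of $3\times2$ matrices of rank two, and $\cD(G/U_P)$ is the Weyl
algebra of the space of all $3\times2$ matrices. The opposite parabolic
gives the dual space, and the two algebras are identified by the Fourier
transform. Consider the $\delta$-module of the subspace of matrices with
zero second column. Both it and its Fourier transform are supported on
matrices of rank at most one. So both localization functors kill it.
\end{Rem}

\subsection{Proof of Theorem \ref{T:three}}
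Put $G=SL(4)$ and $\lambda=\varpi_1+\varpi_2+4\varpi_3$. Let $P$ be a
Borel subgroup and $H\subset P$ the kernel of $\lambda$, which is
connected. Then $X=G/H=Y\setminus\{0\}$ has dimension $7$, and
$\cD=\cD(X)=\cD(Y)$. Here $X$ has no invariant volume form. However,
\eqref{E:prod} still holds, and so does Lemma \ref{L:inv}, whose proof
needs only $\delta\ne0$. Thus $\cD^G=\CC[t]$, and $\cU$ is the family of
Verma modules $\cU_t$ with highest weights $t\lambda$.

The group $M=\Gm$ gives a grading $\cD=\bigoplus\cD^k$. Let $J\ne0$ be
the two-sided ideal generated by all $\cD^k$ with $k\ne0$. Then
$J^G=\sum_{k\ne0}(\cD^{-k}\cD^k)^G$. By \eqref{E:prod}, $J^G$ is spanned
by polynomials whose value at $t$ is a composition
\[
\cU_t\to V^*\otimes\cU_{t+k}\to\cU_t,\qquad k\ne0 .
\]
If such a value is non-zero, then $\cU_t$ is a direct summand of
$V^*\otimes\cU_{t+k}$.

Take $t=-1/2$. The positive coroots on which $(t+k)\lambda+\rho$ is
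integral are $\alpha_1^\vee+\alpha_2^\vee$, $\alpha_3^\vee$ and their
sum. Its values on them are
\[
1+2k,\qquad-1+4k,\qquad6k .
\]
We use the standard criteria for a Verma module to be projective or
simple in category $\cO$ \cite{Hu}. For $k\ge1$ all three values are
positive, so $V^*\otimes\cU_{t+k}$ is projective. But $\cU_t$ is not
projective, because of the value $-1$ at $k=0$. For $k\le-1$ all three
are negative, so $\cU_{t+k}$ is simple and $V^*\otimes\cU_{t+k}$ is
tilting. A tilting Verma module is simple, and $\cU_t$ is not, because of
the value $1$ at $k=0$. Hence $J^G$ vanishes at $-1/2$, and $J\ne\cD$.

The $M$-invariant part $R^0$ of $R$ consists of the functions on $Z/M$,
and the zero divisor of the symbol of $t$ there is $T^*(G/P)$. So
$R^0/tR^0$ embeds in $\cO(T^*(G/P))$, which is generated by $\fg$ by
Kostant's theorem. By induction on the degree, $\fg$ and $t$ generate
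$R^0$, and hence $\cD^0$. The non-zero algebra $\cD/J$ is a quotient of
$\cD^0$, and $t$ acts by a scalar on each of its simple modules. So $\cD$
maps onto a primitive quotient of $U(\fg)$. By Duflo's theorem this
quotient acts on a simple highest weight module, whose Gelfand--Kirillov
dimension is at most $6$. By Theorem \ref{T:one}(3), the injective
dimension of $\cD$ is at least $14-6=8$. \qed

\subsection{Proof of Proposition \ref{P:main}}\label{SS:proof}
We return to the setting of \S\ref{SS:not}. Put $V=V_\mu$, $E=E_\mu$,
$F=V^*\otimes\cU$, and $\Ind=U(\fg)\otimes_{U(\fp)}(-)$. Then
$F=\Ind(V^*\otimes U(\fm))$. A composition series of the $P$-module $V^*$,
with quotients $E_i$, gives a filtration of $F$ with
$F_i/F_{i-1}=\Ind(E_i\otimes U(\fm))$. The extremal weight $-\mu$ occurs
in exactly one quotient $E_s$, and $E_s=E^*$.

The algebra $\cZ$ acts on $F$ from the right. Let $\Omega$ be the Casimir
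element of $\fg$, normalized to act by $|\xi+\rho|^2$ on modules with
highest weight $\xi$. Both actions preserve the filtration and commute
with each other, with $\fg$, and with $P$. Put
\[
q_i(x,u)=\prod_\eta\bigl(u-|x+\eta+\rho_K|^2\bigr)\in\cZ[u],\qquad
q=\prod_{i\ne s}q_i ,
\]
where $\eta$ runs over the $K$-dominant weights of $E_i$.

\begin{Lem}\label{L:cas}
The operator $q_i(\Omega)$ kills $F_i/F_{i-1}$, and
$q(\chi+\mu,|\chi+\rho_K|^2)\ne0$.
\end{Lem}

\begin{proof}
On $\Ind(E_i\otimes U(\fm))$ the operator $\Omega$ is induced by a central
element of $U(\fl)$. Finite-dimensional irreducible modules separate the
elements of $U(\fm)$. So it suffices to prove the first claim with
$U(\fm)$ replaced by such a module $N$, say with parameter $x$. The
constituents of $E_i\otimes N$ have highest weights
$x+\eta+\rho_K-\rho$, with $\eta$ a $K$-dominant weight of $E_i$. The
claim follows.

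For the second claim, let $\eta\ne-\mu$ be a $K$-dominant weight of $V^*$.
The real part of $|\chi+\mu+\eta+\rho_K|^2-|\chi+\rho_K|^2$ is
\[
|\mu+\eta|^2+2(\re\chi,\mu+\eta)+2(\rho_K,\eta).
\]
The first term is positive and the third is non-negative. Since $\mu$ is
adapted to $\chi$, some closed Weyl chamber of $G$ contains both $\mu$
and $\re\chi$. For this chamber $-\mu$ is the lowest weight of $V^*$, so
$\mu+\eta$ is a sum of positive roots. Hence the second term is
non-negative as well.
\end{proof}

Put $F'=F_s/F_{s-1}$. By Lemma \ref{L:cas}, $\prod_{i>s}q_i(\Omega)$ maps
$F$ into $F_s$, and so defines a map $p:F\to F'$. Similarly,
$\prod_{i<s}q_i(\Omega)$ kills $F_{s-1}$, and so defines a map
$\iota:F'\to F$. For any $z'\in\cZ$ we have
\[
\theta:=p\circ zz'\circ\iota=zz'q(\Omega)\quad\text{on }F'.
\]
The left $U(\fm)$-module $E^*\otimes U(\fm)$ is freely generated by
$E^*\otimes1$. Hence $F'\simeq\cU^{\oplus\dim E}$, and $\theta$ is a
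matrix over $U(\fm)$. Since $p$ is $P$-equivariant, its components
$F\to\cU$ span a quotient of the $M$-module $E$. By \eqref{E:prod}, the
entries of $\theta$ therefore lie in $\cD z\cD(\mu)$. So does the trace
$\tau$ of $\theta$, and $\tau\in\cZ$ because $\theta$ is $M$-invariant.
It remains to choose $z'$ so that $\tau(\chi)\ne0$.

Let $\Pi(x)=\prod(x,\alpha)$, the product being over the positive roots
of $M$. We claim that
\begin{equation}\label{E:trace}
\Pi(x)\,\tau(x)=\sum_\nu(zz'\Pi)(x+\nu)\;
q\bigl(x+\nu,|x+\rho_K|^2\bigr),
\end{equation}
where $\nu$ runs over the weights of $E$, with multiplicities. Indeed,
let $N$ be a finite-dimensional irreducible $\fm$-module whose parameter
$x$ is far from the walls. The matrix $\theta$ acts on
\[
\Hom_{U(\fm)}(E^*\otimes U(\fm),N)=E\otimes N
\]
with trace $\tau(x)\dim N$. Here the right action of $\cZ$ becomes its
diagonal action on $E\otimes N$, and $\Omega$ becomes the scalar
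$|x+\rho_K|^2$. The constituents of $E\otimes N$ have parameters $x+\nu$.
Weyl's dimension formula gives \eqref{E:trace} for such $x$, and these
$x$ are Zariski dense.

Let $W_0$ be the stabilizer of $\chi$ in $W_M$. The weights $\mu$ and
$\re\chi+\mu$ are regular for $W_M$. We claim that
$\chi+\nu\in W_M(\chi+\mu)$ only if $\nu\in W_0\mu$. Suppose that
$\chi+\nu=w(\chi+\mu)$, and compare the lengths of the real parts. Since
$|\nu|^2\le|\mu|^2$ and $(\re\chi,\nu)\le(\re\chi,\mu)$, both are
equalities. So $\nu=w'\mu$ for some $w'\in W_M$ which fixes $\re\chi$.
Regularity of $\re\chi+\mu$ gives $w'=w$, and then $w\chi=\chi$.

Write $\Pi=\Pi_0\Pi_1$, where $\Pi_0$ is the product of the factors that
vanish at $\chi$. The group $W_0$ is generated by reflections, and it
acts on $\Pi_0$ by the sign character. Put
\[
f(x)=(zz'\Pi)(x+\mu)\;q\bigl(x+\mu,|x+\rho_K|^2\bigr).
\]
By the hypothesis on $z$ and Lemma \ref{L:cas}, $f(x)$ is the product of
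$z'(x+\mu)$ and a polynomial which does not vanish at $\chi$.

As the $W_M$-orbit of $\chi+\mu$ is free, we can prescribe any finite jet
of $z'$ at $\chi+\mu$, while making $z'$ vanish to any given order on
finitely many other orbits. Choose $z'$ so that $f-\Pi_0$ vanishes at
$\chi$ to order greater than $\deg\Pi_0$, and so that $z'$ vanishes to
this order at $\chi+\nu$ for all weights $\nu\notin W_0\mu$ of $E$. The
term of \eqref{E:trace} with $\nu=w\mu$ is
$\operatorname{sgn}(w)f(w^{-1}x)$. Thus $\Pi\tau$ agrees with
$|W_0|\,\Pi_0$ at $\chi$ up to terms of order greater than $\deg\Pi_0$.
Hence $\tau(\chi)=|W_0|/\Pi_1(\chi)\ne0$. \qed

\end{document}
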